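\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\n{\mathfrak{n}}
\def\Aut{\mathsf{Aut}}
\def\Pic{\mathrm{Pic}}
\def\NS{\mathrm{NS}}
\def\CH{\mathrm{CH}}
\def\ch{\mathrm{ch}}
\def\td{\mathrm{td}}
\def\Sym{\mathrm{Sym}}

\title{Wild automorphisms: fourfolds and the semisimple case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reichstein, Rogalski and Zhang conjectured that a projective variety $X$ is abelian as soon as it has an automorphism $f$ all of whose orbits are Zariski dense. We prove this for complex fourfolds, and in every dimension when $f$ acts semisimply on the N\'eron--Severi group. The main step concerns uniruled varieties. For the others we use two recent results on abundance.
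\end{abstract}

\maketitle

\section{Introduction}

\subsection{Automorphisms without invariant subvarieties}
An automorphism $f$ of an irreducible complex projective variety $X$ is \emph{wild} if $\emptyset$ and $X$ are the only $f$-invariant Zariski closed subsets. A very general translation of an abelian variety is wild. Reichstein, Rogalski and Zhang met these maps in their study of projectively simple rings, and conjectured that they exist only on abelian varieties \cite[Conjecture 0.3]{RRZ}. We settle the conjecture in dimension four, and in any dimension when the action on divisor classes has no non-trivial Jordan block.

\begin{thm}\label{thm:main}
Let $f$ be a wild automorphism of a complex projective variety $X$. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $\dim(X)\leq 4$;
\item[(ii)] $f^*$ is diagonalizable on $\NS(X)\otimes\C$.
\end{itemize}
Then $X$ is an abelian variety.
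\end{thm}

No restriction is put on the entropy of $f$. The proof quotes two theorems from recent preprints.
\begin{itemize}
\item[(NV)] A projective manifold with pseudo-effective canonical class has non-negative Kodaira dimension \cite{O1}.
\item[(SA)] On a projective manifold with numerically trivial canonical class, every nef $\Q$-divisor is numerically equivalent to a semiample one \cite[Corollary 1.2]{O2}.
\end{itemize}
They are used only in Section~\ref{par:end}. The next two statements, which contain the main part of the argument, are independent of them.

\begin{thm}\label{thm:red}
Let $f$ be a wild automorphism of a uniruled variety $X$ whose maximal rationally connected quotient is an abelian variety. If \textup{(i)} or \textup{(ii)} holds, there is an $f$-equivariant morphism from $X$ onto a uniruled projective variety of smaller dimension.
\end{thm}

We call such a morphism a \emph{reduction} of $(X,f)$.

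\begin{cor}\label{cor:irr}
A uniruled fourfold with positive irregularity has no wild automorphism.
\end{cor}

The proof of Theorem~\ref{thm:red} rests on multilinear intersection forms with values in the Chow ring of the abelian variety. A translation acts trivially on cohomology but not on Chow groups, and the equivariance of these forms forces certain Chern numbers of direct images to vanish.

\begin{rem}
The conjecture is proved for surfaces in \cite{RRZ}. Kirson \cite{Ki} studied the case of Kodaira dimension zero. Oguiso and Zhang showed that, in dimension at most three, $X$ is abelian or is a Calabi--Yau threefold with finite fundamental group \cite[Theorem 1.2]{OZ}; they reduced the exclusion of the second case to an abundance-type conjecture. For fourfolds they obtained the weaker conclusion that $f$ has zero entropy, except when $\kappa(X)=-\infty$ and $q(X)\in\{1,2\}$ \cite[Theorem 1.5]{OZ}. See \cite{CP} for the analogous problem in the Euclidean topology.
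\end{rem}

\begin{rem}
We do not prove the conjecture in full. By Theorems~\ref{thm:main} and~\ref{thm:nonuni}, what remains open is the case of a uniruled variety of dimension at least five on whose N\'eron--Severi group $f^*$ is not semisimple.
\end{rem}

\section{Intersection forms with values in the base}

\subsection{Preliminaries}\label{par:prelim}
Let $f$ be a wild automorphism of $X$. Then $X$ is smooth and the positive iterates of $f$ are wild. An equivariant morphism onto a projective variety is smooth, and the induced automorphism is wild \cite[Lemma 2.5]{OZ}. A coherent sheaf $\mathcal E$ with $f^*\mathcal E\cong\mathcal E$ is locally free, because its singular set is invariant.

If $f$ permutes the general fibers of a rational fibration, this fibration is given by an equivariant morphism. Indeed, take for base the normalized closure of the family of general fibers in the Chow variety. Then $f$ acts on it by an automorphism, so the indeterminacy set is invariant, hence empty.

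When $X$ is uniruled, its maximal rationally connected fibration is an equivariant smooth morphism
\[
\pi\colon X\to Y,\qquad \pi\circ f=g\circ\pi,
\]
with $0<\dim(Y)<\dim(X)$ \cite[Lemma 2.8]{OZ}. We write $F$ for a fiber and $d$ for its dimension. Every fiber is rationally connected, so $H^i(F,\mathcal O_F)=0$ for $i>0$. \emph{Until the end of Section~\ref{par:low}, $X$ is uniruled and $Y$ is an abelian variety.}

\subsection{An invariant complement}
Let $\td_i\in \CH^i(X)_\Q$ be the Todd classes of $T_{X/Y}$. Consider the symmetric multilinear maps
\[
Q_{i,j}\colon \Pic(X)_\Q^{\,i}\to \CH^j(Y)_\Q,\qquad
Q_{i,j}(L_1,\dots,L_i)=\pi_*(L_1\cdots L_i\cdot \td_{d+j-i}).
\]
They intertwine $f^*$ and $g^*$. (Integer-valued forms of this kind, built from the canonical class, are used in \cite[\S 3]{BC} to bound automorphism groups.)

Since $\chi(\mathcal O_F)=1$, the map $Q_{1,1}$ is a left inverse of $\pi^*$. Its kernel $V$ gives an $f^*$-invariant decomposition
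\[
\Pic(X)_\Q=V\oplus\pi^*\Pic(Y)_\Q .
\]
A line bundle which is numerically trivial on one fiber has a power which comes from $Y$. Thus $V\cong\NS(X)_\Q/\pi^*\NS(Y)_\Q$, and $V$ embeds in $\NS(F)_\Q$. It contains $\pi$-ample classes and an $f^*$-invariant lattice.

Let $\n$ be the logarithm of the unipotent part of $f^*|_V$, and put
\[
V_0=\ker(\n).
\]
This is the largest invariant subspace of $V$ on which $f^*$ is semisimple. Under hypothesis (ii), $V_0=V$.

\subsection{Invariant cycles}
Write $g(y)=u(y)+a$, with $u$ a group automorphism. As $g$ has no fixed point, $u-1$ is not surjective. Hence the neutral component $B$ of $\ker(u-1)$ has dimension $e\geq1$. The maps $\iota_y\colon B\to Y$, $b\mapsto y+b$, satisfy $g\circ\iota_y=\iota_{g(y)}$.

Fix a very ample divisor $h$ on $B$. For $\gamma\in\CH^j(Y)_\Q$ with $1\leq j\leq e$, set
\[
\deg_B(\gamma)=\deg(\iota_y^*\gamma\cdot h^{e-j}).
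\]
This number is independent of $y$, and $\deg_B(g^*\gamma)=\deg_B(\gamma)$. The next proof uses Matsusaka's endomorphism attached to two cycles \cite{Ma}.

\begin{lem}\label{lem:cycle}
If $g^*\gamma=\gamma$ in $\CH^j(Y)_\Q$, then $\deg_B(\gamma)=0$.
\end{lem}

\begin{proof}
After taking a multiple, $\gamma$ is an invariant element of $\CH^j(Y)$. Let $s\colon Y\times B\to Y$ be the addition. The class $\Gamma=s^*\gamma\cdot p_B^*h^{e-j}$ is a family of zero-cycles $\iota_y^*\gamma\cdot h^{e-j}$ on $B$. Summing their points in the group $B$ gives a morphism $\psi\colon Y\to B$. It satisfies $\psi\circ g=\psi$, so it is constant because $g$ is wild.

The action of $\psi$ on $H^1(\,\cdot\,,\R)$ is that of the correspondence $\Gamma$. We compute the trace of $(\psi|_B)^*$. Represent $\gamma|_B$ by a translation-invariant form $\gamma_0$ of degree $2j$. Let $(v_i)$ and $(\xi_i)$ be dual bases of invariant real vector fields and $1$-forms on $B$. On $B\times B$, the component of $s^*\gamma_0$ in $H^1\otimes H^{2j-1}$ is $\sum_i\xi_i\otimes(v_i\lrcorner\gamma_0)$. Up to sign, the trace is therefore
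\[
\sum_i\int_B\xi_i\wedge(v_i\lrcorner\gamma_0)\wedge h^{e-j}=2j\deg_B(\gamma).
\]
Since $\psi$ is constant, this number is zero.
\end{proof}

\begin{prop}\label{prop:chern}
If the class of a line bundle $L$ lies in $V_0$, then
\[
\deg_B\ch_j(R\pi_*L)=0\qquad(1\leq j\leq e).
\]
\end{prop}

\begin{proof}
By Grothendieck--Riemann--Roch, $\ch_j(R\pi_*L)=\sum_iQ_{i,j}(L,\dots,L)/i!$. The image $I$ of $\Sym^iV_0$ under $Q_{i,j}$ is a finite dimensional space on which $g^*$ is semisimple. So $I$ is the sum of $(g^*-1)I$ and of the space of fixed vectors. The form $\deg_B$ vanishes on the first summand by invariance, and on the second by Lemma~\ref{lem:cycle}.
\end{proof}

\section{Flat direct images}

This section is devoted to the following statement, which contains case (ii) of Theorem~\ref{thm:red}.

\begin{prop}\label{prop:key}
If $V_0$ contains a $\pi$-ample class, then $(X,f)$ has a reduction.
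\end{prop}

\subsection{From big classes to ample classes}
The next lemma is related to Xie's description of the spectra of the big and ample cones \cite{Xie}. Its proof uses invariant measures on Noetherian spaces, in the manner of Gignac \cite{Gi}.

\begin{lem}\label{lem:ample}
Let $\phi$ be an automorphism of a projective variety $M$. Let $\mathcal S$ be a $\phi$-invariant set of irreducible curves, $\mathcal Z\subset N_1(M)_\R$ the closed convex cone that they generate, and $U\subset\NS(M)_\R$ a $\phi^*$-invariant subspace. Suppose that there are a class $L\in U$, an ample class $A$, and a closed subset $W$ containing no periodic subvariety, such that
\[
L\cdot\Gamma\geq A\cdot\Gamma\quad\text{for all }\Gamma\in\mathcal S\text{ with }\Gamma\not\subset W.
\]
Then some class of $U$ is positive on $\mathcal Z\setminus\{0\}$.
\end{lem}

\begin{proof}
If not, the separation theorem gives $\mathcal Z\cap U^\perp\neq\{0\}$. This closed invariant cone contains no line. By the Perron--Frobenius theorem, it contains a class $z\neq0$ with $\phi_*z=\mu z$ and $\mu>0$.

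Write $z=\lim[Z_i]$, where each $Z_i$ is a positive combination of curves of $\mathcal S$, and fix a non-principal ultrafilter on the indices. For a constructible set $T$, let $Z_i(T)$ be the part of $Z_i$ whose generic points lie in $T$, and let $z(T)$ be the limit of $[Z_i(T)]$ along the ultrafilter. The function $T\mapsto z(T)$ is finitely additive, with values in the compact set $J=\mathcal Z\cap(z-\mathcal Z)$. A Banach limit over $k\geq0$ of the numbers $A\cdot z(\phi^{-k}T)$ then defines a finite, finitely additive, $\phi$-invariant measure $m(T)$.

We claim that $m(W)=0$. Otherwise, choose a minimal closed set $T\subset W$ with $m(T)>0$. It is irreducible and not periodic. By minimality, the sets $\phi^k(T)$ meet pairwise in sets of measure zero. They all have the same positive measure, which contradicts the finiteness of $m$.

Hence $w_k=z(\phi^{-k}W)$ tends to $0$ along a subsequence. The map $\Phi=\mu^{-1}\phi_*$ preserves $J$, so its powers are bounded on the linear span of $J$. Thus $\Phi^kw_k\to0$ along the same subsequence. Now $z-\Phi^kw_k=\Phi^k(z-w_k)$ is a limit of positive combinations of curves of $\mathcal S$ not contained in $W$, so
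\[
(L-A)\cdot(z-\Phi^kw_k)\geq0 .
\]
In the limit we get $0=L\cdot z\geq A\cdot z>0$, which is absurd.
\end{proof}

\begin{cor}\label{cor:big}
If an $f^*$-invariant subspace of $V_\R$ contains a $\pi$-big class, it contains a $\pi$-ample class.
\end{cor}

\begin{proof}
Modulo $\pi^*\NS(Y)_\R$, write the $\pi$-big class as $A+E$ with $A$ ample and $E$ effective. Apply the lemma to the curves contracted by $\pi$, with $W$ the support of $E$, and use Kleiman's criterion.
\end{proof}

\subsection{Semistability}
Let $L$ be a $\pi$-very ample line bundle with class in $V_0$, such that $R^i\pi_*L^m=0$ for all $i,m\geq1$. Put $E_m=\pi_*L^m$. Fix a smooth irreducible curve $C\subset B$ cut out by $e-1$ members of $|h|$. By Proposition~\ref{prop:chern}, the vector bundles $(\iota_y^*E_m)|_C$ have degree zero.

\begin{lem}\label{lem:ss}
For each $m\geq1$, the bundle $(\iota_y^*E_m)|_C$ is semistable for general $y\in Y$.
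\end{lem}

\begin{proof}
Consider $M=X\times C$, its automorphism $\phi=f\times\mathrm{id}$, and the morphism
\[
\rho\colon M\to Y,\qquad\rho(x,c)=\pi(x)-c .
\]
Since $u$ fixes $B$ pointwise, $\rho\circ\phi=g\circ\rho$. The fiber $M_y$ is the pull-back of $X\to Y$ by $\iota_y|_C$. We keep the same notation for classes on $X$ and their pull-backs to $M$.

Suppose that the lemma fails. Semistability is an open condition, so for every $y$ the bundle $(\iota_y^*E_m)|_C$ contains a semistable subbundle $G$ of positive degree. Such a bundle is ample. For $c\in C$ and $k$ large, $\Sym^kG\otimes\mathcal O_C(-c)$ is globally generated, and the multiplication map from $\Sym^kG$ to $(\iota_y^*E_{mk})|_C$ is not zero. Thus $mkL-F$ is effective on $M_y$. As $L+tF$ is ample on $M_y$ for large $t$, the class $L$ is big on $M_y$. Consequently $L$ is $\rho$-big, and
\[
L+\rho^*N\equiv A+E
\]
for some $\Q$-divisors $N$, $A$, $E$, with $A$ ample and $E$ effective.

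Let $W$ be the union of the components of $E$ that dominate $C$. Since the iterates of $f$ are wild, every periodic subvariety of $M$ contains a slice $X\times\{c\}$. So $W$ contains no periodic subvariety.

Let $\Gamma\not\subset W$ be an irreducible curve contracted by $\rho$. If $\Gamma$ is not in the support of $E$, then $L\cdot\Gamma\geq A\cdot\Gamma$. Otherwise $\Gamma$ lies in a slice, hence in a fiber of $M\to Y\times C$. Since $L$ is ample for this morphism, $L\cdot\Gamma\geq\varepsilon A\cdot\Gamma$ for some $\varepsilon\in(0,1)$ independent of $\Gamma$.

Lemma~\ref{lem:ample}, applied with $\varepsilon A$, gives a $\rho$-ample class in $V_0\otimes\R$. By openness, there is a $\rho$-ample line bundle $L'$ with class in $V_0$. For large $k$, Riemann--Roch on $C$ gives
\[
\deg_B\ch_1(R\pi_*L'^k)=\chi(M_y,L'^k)-\chi(F,L'^k)\,\chi(\mathcal O_C).
\]
The first term grows like a positive multiple of $k^{d+1}$ and the second is $O(k^d)$. This contradicts Proposition~\ref{prop:chern}.
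\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Let $y\in Y$ be very general. For each $m$, Lemma~\ref{lem:ss} shows that $\iota_y^*E_m$ is semistable on a general translate of $C$ in $B$. Hence it is slope semistable with respect to $h$. By Proposition~\ref{prop:chern}, it satisfies $\ch_1\cdot h^{e-1}=0$ and, if $e\geq2$, $\ch_2\cdot h^{e-2}=0$. A semistable vector bundle with these properties is a successive extension of unitary flat bundles \cite[Theorem 2]{Si}, so it is numerically flat.

We now use a criterion of Cao and H\"oring \cite[Proposition 4.1]{CH}, in the form given in \cite[\S 1.2]{Wa}: a flat projective fibration over a projective manifold is locally constant if the direct images of all positive powers of a relatively very ample line bundle are numerically flat. Here this means that
\[
\pi^{-1}(y+B)\cong(\C^e\times F)/\pi_1(B),
\]
where $\pi_1(B)$ acts diagonally. The constant vector fields of $\C^e$ descend to the quotient. Therefore $\Aut^0(\pi^{-1}(y+B))$ surjects onto $B$, and is not affine.

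Let $K=\C(Y/B)$, and let $X_K$ be the generic fiber of the equivariant morphism $X\to Y/B$. A very general fiber is identified with $X_{\overline K}$ through a field isomorphism $\C\cong\overline K$. So the algebraic $K$-group $\Aut^0(X_K)$ is not affine. The quotient of a connected algebraic group by its center is affine (see \cite{Br}). Hence the neutral component $Z$ of the center of $\Aut^0(X_K)$ is not affine either. Let $Z_a$ be the largest connected affine subgroup of $Z$. The map $f$ acts semilinearly on $X_K$ and normalizes both $Z$ and $Z_a$.

By Borel's theorem, the fixed locus of the commutative group $Z_a$ is not empty. Its closure in $X$ is $f$-invariant, hence equal to $X$. Thus $Z_a$ is trivial, and $Z$ is a non-zero abelian variety by Chevalley's theorem.

The general orbits of $Z$ are the general fibers of an $f$-invariant rational fibration. By Section~\ref{par:prelim}, we obtain an equivariant morphism $X\to X'$ whose general fibers are abelian varieties of positive dimension. A rational curve through a general point of $X$ is not contracted, so $X'$ is uniruled. This is the required reduction. \qed

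\section{Fibers of dimension at most three}\label{par:low}

We now prove case (i) of Theorem~\ref{thm:red}. By Proposition~\ref{prop:key}, we may assume $\n\neq0$. If $d=1$, then $\dim(V)=1$ and $\n=0$. So either $d=2$, or $d=3$ and $Y$ is an elliptic curve.

\subsection{Invariant line bundles}

\begin{lem}\label{lem:eff}
Let $D$ be a line bundle on $X$ such that $f^*D\cong D$, $\pi_*D\neq0$ and $D|_F\not\equiv0$. Then $(X,f)$ has a reduction.
\end{lem}

\begin{proof}
The cokernel of $\pi^*\pi_*D\to D$ is supported on a proper invariant subset, so it vanishes. We get an equivariant morphism with connected fibers
\[
X\to X'=\mathrm{Proj}_Y\bigoplus_{m\geq0}\pi_*D^m .
\]
The general fibers of $X'\to Y$ are rationally connected of positive dimension, so $X'$ is uniruled. If $\dim(X')<\dim(X)$, we are done. Otherwise $X\to X'$ is smooth and birational, hence an isomorphism, and $D$ is $\pi$-ample. The component of $D$ in $V$ is fixed by $f^*$, so Proposition~\ref{prop:key} applies.
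\end{proof}

Suppose for a moment that all eigenvalues of $f^*|_V$ have modulus one. By Kronecker's theorem, some power $(f^r)^*$ is unipotent on $V$, and it is not the identity since $\n\neq0$. Let $H$ be a general ample class and $H_V$ its component in $V$. The polynomial $k\mapsto(f^{rk})^*H_V$ is not constant. Its leading coefficient $D_0$ is $\pi$-nef and fixed by $(f^r)^*$. A multiple of $\sum_{i=0}^{r-1}(f^i)^*D_0$ is then the class of a line bundle $D$ such that
\begin{equation}\label{eq:D}
f^*D\cong D,\qquad D\text{ is $\pi$-nef},\qquad 0\neq[D]\in\n(V).
\end{equation}
If $Y$ is a curve, $g^*$ is trivial on $\NS(Y)$. Then $D_0$ is also the leading coefficient of $(f^{rk})^*H$ in $\NS(X)_\Q$, so $D$ is nef on $X$.

\subsection{Surface fibers}
Assume $d=2$. The intersection form of $F$ is Lorentzian on $V$, and $f^*$ preserves it. An isometry of a Lorentzian space which is not semisimple has only eigenvalues of modulus one. So there is a line bundle $D$ as in \eqref{eq:D}.

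Every $f^*$-invariant linear form on $V$ vanishes on $\n(V)$. On $F$ this gives $D^2=D\cdot K_F=0$, whence $\chi(F,D)=1$. Moreover $h^2(F,D)=h^0(F,K_F-D)=0$, because $D|_F$ is nef and $K_F$ is not pseudo-effective. Thus $\pi_*D\neq0$, and Lemma~\ref{lem:eff} applies.

\subsection{Threefold fibers: eigenvalues of modulus one}
Assume that $d=3$ and that all eigenvalues of $f^*|_V$ have modulus one. Let $D$ be the nef line bundle constructed above. We adapt a non-vanishing argument of Demailly, Peternell and Schneider \cite{DPS}.

Endow $D$ with a semi-positive metric with minimal singularities. Its pull-back by $f$ also has minimal singularities, so its Lelong numbers are $f$-invariant. By Siu's theorem, their positive upper level sets are proper algebraic subsets, hence empty. By Skoda's theorem, all powers of the metric have trivial multiplier ideal. By Fubini's theorem, the same holds on almost every fiber; take such a fiber $F$ which is also very general.

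The hard Lefschetz theorem of \cite{DPS} now gives surjections
\[
H^0(F,\Omega_F^{3-q}\otimes D^m)\to H^q(F,K_F\otimes D^m)\qquad(m\geq1).
\]
The polynomial $\chi(F,K_F\otimes D^m)$ has constant term $-1$. So there is an integer $p$ such that, for infinitely many $m$, the image $\mathcal G_m$ of
\[
\pi^*\pi_*(\Omega^p_{X/Y}\otimes D^m)\otimes D^{-m}\to\Omega^p_{X/Y}
\]
is not zero.

The coherent subsheaves $\sum_{m\geq k}\mathcal G_m$ are $f$-invariant, so they are subbundles. They decrease with $k$, and therefore stabilize to a subbundle $\mathcal G\neq0$. For any large $k$, we can choose a generic basis of $\mathcal G$ among the twisted sections with $m\geq k$. Its exterior product shows that $\pi_*(\det\mathcal G\otimes D^l)\neq0$ for some $l\geq k$. The line bundles $\det\mathcal G\otimes D^l$ are $f$-invariant, and at most one of them is numerically trivial on $F$. Again Lemma~\ref{lem:eff} applies.

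\subsection{Threefold fibers: the remaining case}
Assume that $d=3$ and that some eigenvalue of $f^*|_V$ has modulus different from one. We show that $V_0$ contains a $\pi$-ample class; Proposition~\ref{prop:key} then completes the proof of Theorem~\ref{thm:red}.

All products below are computed on $F$. Let $V(\alpha)\subset V_\C$ denote the generalized eigenspace of $f^*$ for $\alpha$. By invariance, a product of three generalized eigenvectors vanishes unless the product of their eigenvalues is $1$.

Since $\det(f^*|_V)=\pm1$, the Perron--Frobenius theorem provides $\pi$-nef eigenvectors $\theta_+$ and $\theta_-$ with eigenvalues $\lambda_+>1>\lambda_->0$. Put
\[
\theta=\theta_++\theta_-,\qquad\mu=(\lambda_+\lambda_-)^{-1}.
\]
By the Hodge index theorem, $H\theta_+\theta_->0$ for every $\pi$-ample class $H$. So there is a real class $\xi\in V(\mu)$ with $\xi\theta_+\theta_->0$. As $\mu\lambda_\pm^2\neq1$, we have $\xi\theta_\pm^2=0$, and thus $\xi\theta^2>0$. Write $\xi=H_1-H_2$ with $H_1$ and $H_2$ $\pi$-ample. For large $t$,
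\[
(H_1+t\theta)^3-3(H_1+t\theta)^2H_2=t^3\theta^3+3t^2\xi\theta^2+O(t)>0 .
\]
By Siu's inequality \cite[Theorem 2.2.15]{La}, $\xi+t\theta$ is $\pi$-big. Corollary~\ref{cor:big} gives a $\pi$-ample class
\[
A=\xi'+t_+\theta_++t_-\theta_-,\qquad\xi'\in V(\mu).
\]
It now suffices to prove that $\n V(\mu)=0$, for then $A\in V_0\otimes\R$. Suppose not, and let $k\geq1$ be the largest integer with $\n^kV(\mu)\neq0$.

Consider the bilinear forms $q_\pm(v,w)=\theta_\pm vw$. By the Hodge index theorem, $q_\pm$ is Lorentzian on $V_\R/\ker(q_\pm)$, and $\lambda_\pm^{1/2}f^*$ induces an isometry of this quotient. If this isometry is semisimple, then $\n(V)\subset\ker(q_\pm)$. If it is not, all eigenvalues of $f^*$ on the quotient have modulus $\lambda_\pm^{-1/2}$; since $\xi\notin\ker(q_\pm)$, this forces $\mu=\lambda_\pm^{-1/2}$.

The second alternative therefore occurs for at most one sign. When it occurs, $\mu$ is a positive algebraic unit different from $1$, and we choose a Galois conjugate $\nu$ of $\mu$ with $|\nu|\neq\mu$. Otherwise we set $\nu=\mu$. In all cases,
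\[
\n V(\nu)\subset\ker(q_+)_\C\cap\ker(q_-)_\C .
\]
As $\n$ is defined over $\Q$, it has the same order of nilpotency on $V(\mu)$, $V(\nu)$ and $V(\bar\nu)$. Choose $v\neq0$ in $\n^kV(\nu)$. Then
\[
A\theta v=0\quad\text{and}\quad Av\bar v=\xi'v\bar v .
\]

On each of these three spaces, complete $\n$ to an $\mathfrak{sl}_2$-triple in which it lowers the weights. The weights lie in $[-k,k]$, and $v$ and $\bar v$ have weight $-k$. So $\xi'\otimes v\otimes\bar v$ has only components of negative weight, and lies in the image of $\n$ acting as a derivation. The trilinear intersection form is invariant, so it vanishes on this image. Hence $Av\bar v=0$. Since $A\theta v=0$ and $A\theta^2>0$, the Hodge index theorem gives $v=0$, a contradiction. \qed

\subsection{Proof of Corollary~\ref{cor:irr}}
Suppose that such a fourfold has a wild automorphism. The base $Y$ has dimension at most three and positive irregularity, so it is abelian by \cite[Theorem 1.2]{OZ}. Theorem~\ref{thm:red} yields a wild automorphism of a uniruled variety of dimension at most three, which the same result of \cite{OZ} excludes. \qed

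\section{Varieties which are not uniruled}

We first produce periodic points on Calabi--Yau manifolds, and then conclude.

\begin{prop}\label{prop:per}
Let $X$ be a projective manifold of dimension $n$ with $H^{0,q}(X)=0$ for all odd $q<n$. Let $f$ be an automorphism of $X$ whose spectral radius on $\NS(X)_\R$ is larger than $1$. Then $f$ has a periodic point.
\end{prop}

\subsection{Lefschetz modules}
We use the language of nilpotent orbits \cite{Sch,CKS}. A \emph{Lefschetz module of weight $w$} consists of:
\begin{itemize}
\item a finite dimensional real vector space $M$, with a bigrading of $M_\C$ such that $\overline{M^{p,q}}=M^{q,p}$;
\item a non-degenerate $(-1)^w$-symmetric form $S$ on $M$;
\item a real vector space $\mathfrak a$ of commuting $S$-skew endomorphisms of bidegree $(1,1)$, and a non-empty open convex cone $\mathcal C\subset\mathfrak a$.
\end{itemize}
Setting $\mathcal F^r=\bigoplus_{q\leq w-r}M^{p,q}$, we require that $e^{iN}\mathcal F$ be a Hodge structure of weight $w$ polarized by $S$, for every $N\in\mathcal C$. A \emph{similitude of ratio $c>0$} is a real bigraded automorphism $\phi$ which multiplies $S$ by $c$ and satisfies $\phi\,\mathcal C\phi^{-1}=\mathcal C$.

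By the hard Lefschetz theorem and the Hodge--Riemann relations, $H^*(X,\R)$ is a Lefschetz module of weight $n$ (see \cite{Ca}). Here $\mathfrak a=\NS(X)_\R$, $\mathcal C$ is the ample cone, and $S$ is the cup product pairing up to signs. The map $f^*$ is a similitude of ratio $1$.

Let $\phi$ be a similitude of ratio $c$. If $\mathfrak a=0$, then $\phi$ preserves the polarized Hodge structure $\mathcal F$, so its eigenvalues have modulus $\sqrt c$.

Suppose that $\mathfrak a\neq0$. The cone $\overline{\mathcal C}$ contains no line. Indeed, if it contains $\pm\theta$, then $z\mapsto e^{z\theta+iN}\mathcal F$ is a horizontal map from $\C$ to a period domain. Such a map is constant, so $\theta$ preserves $\mathcal F$, and $\theta=0$ in view of its bidegree. Hence there is $\theta\neq0$ in $\overline{\mathcal C}$ with $\phi\theta\phi^{-1}=\mu\theta$ and $\mu>0$.

Take the monodromy filtration of $\theta$, centered at $0$, and the Lefschetz decomposition of its graded space:
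\[
\mathrm{Gr}\,M=\bigoplus_{k\geq0}\ \bigoplus_{l=0}^k\theta^lP_k,\qquad
P_k=\ker(\theta^{k+1}\colon\mathrm{Gr}_k\to\mathrm{Gr}_{-k-2}).
\]
For $N\in\mathcal C$, the map $z\mapsto e^{z\theta}e^{iN}\mathcal F$ is a nilpotent orbit. By Schmid's theorem (\cite[Theorem 6.16]{Sch}, \cite[\S 3]{CKS}), $e^{iN}\mathcal F$ induces on $P_k$ a Hodge structure of weight $w+k$, polarized by $S(\,\cdot\,,\theta^k\,\cdot\,)$. After a Tate twist, this says that $P_k$ is a Lefschetz module of weight $w-k$, for the induced bigrading and the images of $\mathfrak a$ and $\mathcal C$. On it, $\phi$ is a similitude of ratio $c\mu^{-k}$. The image of $\mathfrak a$ in $\mathrm{End}(P_k)$ has smaller dimension, because $\theta$ maps to zero.

\subsection{Proof of Proposition~\ref{prop:per}}
Let $\lambda_p$ be the spectral radius of $f^*$ on $H^{p,p}(X)$, and let $\Lambda=\max_p\lambda_p>1$. By duality, the spectral radius of $(f^{-1})^*$ on each $H^{p,p}(X)$ is also at most $\Lambda$.

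Let $\alpha$ be an eigenvalue of $f^*$ on $H^{p,q}(X)$. Iterate the preceding construction until $\mathfrak a=0$, following at each step a summand in which $\alpha$ occurs. We get eigenvectors $\theta_j$ with eigenvalues $\mu_j>0$, integers $0\leq l_j\leq k_j$, and a final module $P$. With $l=\sum_jl_j$, they satisfy
\begin{equation}\label{eq:alpha}
P^{p-l,q-l}\neq0,\qquad|\alpha|^2=\prod_j\mu_j^{l_j}\cdot\prod_j\mu_j^{-(k_j-l_j)}.
\end{equation}
Since $P$ is a bigraded subquotient of $H^*(X,\R)$, we have $H^{p-l,q-l}(X)\neq0$.

At each step, $\mathfrak a$ is an equivariant quotient of $\NS(X)_\R$. So $\theta_j$ lifts to a generalized eigenvector $\eta_j\in\NS(X)_\R$ for $\mu_j$. The non-degenerate form on $P$ is induced by $S(\,\cdot\,,\prod_j\eta_j^{k_j}\,\cdot\,)$, so $\prod_j\eta_j^{k_j}\neq0$. Its two factors $\prod_j\eta_j^{l_j}$ and $\prod_j\eta_j^{k_j-l_j}$ are thus non-zero generalized eigenvectors, and \eqref{eq:alpha} gives
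\begin{equation}\label{eq:bound}
|\alpha|^2\leq\lambda_l\,\Lambda .
\end{equation}

Now let $p\geq1$ be the smallest index with $\lambda_p=\Lambda$. If $f$ has no periodic point, the Atiyah--Bott formula \cite{AB} for $\Omega_X^p$ gives
\[
\sum_q(-1)^q\,\mathrm{tr}\bigl((f^m)^*\,|\,H^{p,q}(X)\bigr)=0\qquad(m\geq1).
\]
So some eigenvalue $\alpha$ of modulus $\Lambda$ occurs on a space $H^{p,q}(X)$ with $q-p$ odd. By \eqref{eq:bound}, $\lambda_l=\Lambda$, hence $l\geq p$. Since $H^{p-l,q-l}(X)\neq0$, we must have $l=p$ and $H^{0,q-p}(X)\neq0$. But $q-p$ is odd and smaller than $n$, a contradiction. \qed

\subsection{Conclusion}\label{par:end}
This is the only place where (NV) and (SA) are used.

\begin{thm}\label{thm:nonuni}
A projective variety which is not uniruled and has a wild automorphism is an abelian variety.
\end{thm}

\begin{proof}
The canonical class is pseudo-effective \cite{BDPP}, so the Kodaira dimension is non-negative by (NV). By \cite[Proposition 2.6]{OZ}, a finite \'etale cover is then the product of an abelian variety and of simply connected Calabi--Yau manifolds $T$. Each $T$ has a wild automorphism $\tau$, and satisfies $H^{0,q}(T)=0$ for $0<q<\dim(T)$. If there is no factor $T$, the variety is abelian \cite[Proposition 2.13]{OZ}.

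Suppose that there is one. By Proposition~\ref{prop:per} and Kronecker's theorem, we may replace $\tau$ by an iterate which is unipotent on $\NS(T)_\Q=\Pic(T)_\Q$. For $H$ ample, the leading coefficient of the polynomial $k\mapsto(\tau^k)^*H$ is a non-zero invariant nef rational class. By (SA), a multiple of it is a non-trivial invariant line bundle with a non-zero section. An eigenvector of $\tau$ in the space of sections vanishes on an invariant hypersurface, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(X,f)$ be a counterexample of minimal dimension. By Theorem~\ref{thm:nonuni}, $X$ is uniruled. The base of its maximal rationally connected fibration is not uniruled \cite{GHS}, so it is abelian by the same theorem. Theorem~\ref{thm:red} gives a reduction $X\to X'$. The induced automorphism of $X'$ is wild. It satisfies (i) or (ii), because $\dim(X')<\dim(X)$ and $\NS(X')_\Q$ embeds equivariantly in $\NS(X)_\Q$. Being uniruled, $X'$ is a smaller counterexample, a contradiction.
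\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[AB]{AB} M. F. Atiyah, R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II}, Ann. of Math. 88 (1968).

\bibitem[BC]{BC} T. Bayraktar, S. Cantat, \emph{Constraints on automorphism groups of higher dimensional manifolds}, J. Math. Anal. Appl. 405 (2013).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Br]{Br} M. Brion, \emph{Some structure theorems for algebraic groups}, Proc. Sympos. Pure Math. 94 (2017).

\bibitem[CP]{CP} S. Cantat, O. Paris-Romaskevich, \emph{Automorphisms of compact K\"ahler manifolds with slow dynamics}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[CH]{CH} J. Cao, A. H\"oring, \emph{Manifolds with nef anticanonical bundle}, J. Reine Angew. Math. 724 (2017).

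\bibitem[Ca]{Ca} E. Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008).

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem[DPS]{DPS} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. 12 (2001).

\bibitem[Gi]{Gi} W. Gignac, \emph{Measures and dynamics on Noetherian spaces}, J. Geom. Anal. 24 (2014).

\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Ki]{Ki} A. Kirson, \emph{Wild automorphisms of varieties with Kodaira dimension $0$}, Ann. Univ. Ferrara 56 (2010).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Ma]{Ma} T. Matsusaka, \emph{On a characterization of a Jacobian variety}, Mem. Coll. Sci. Univ. Kyoto Ser. A 32 (1959).

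\bibitem[OZ]{OZ} K. Oguiso, D.-Q. Zhang, \emph{Wild automorphisms of projective varieties, the maps which have no invariant proper subsets}, Adv. Math. 396 (2022); numbering as in arXiv:2002.04437.

\bibitem[O1]{O1} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Numerical semiampleness of nef adjoint divisors}, preprint, October 2026, github.com/openai/math.

\bibitem[RRZ]{RRZ} Z. Reichstein, D. Rogalski, J. J. Zhang, \emph{Projectively simple rings}, Adv. Math. 203 (2006).

\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Wa]{Wa} J. Wang, \emph{Structure of projective varieties with nef anticanonical divisor: the case of log terminal singularities}, arXiv:2005.05782.

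\bibitem[Xie]{Xie} J. Xie, \emph{Cohomological Lyapunov multipliers and spectrum of cones}, preprint, 2025.

\end{thebibliography}

\end{document}
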